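\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ot}{\otimes}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\ket}[1]{|#1\rangle}

\begin{document}
\title[Private simultaneous messages from entanglement]{Private simultaneous messages of linear length from shared entanglement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two parties who share entanglement can reveal the value of an arbitrary Boolean function of their inputs to a referee, and nothing else, by simultaneous classical messages of linear length. The proof rests on a nonlocal strategy which turns every function into an inner product. We also obtain two-server private information retrieval with logarithmic communication when the servers are entangled.
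\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}
Let $f:\FF^a\times\FF^b\to\FF$ be a function. Alice holds $x\in\FF^a$, Bob holds $y\in\FF^b$, and each of them sends one message to a referee. The referee should learn $f(x,y)$ and nothing more. This is the model of private simultaneous messages (PSM) of Feige, Kilian and Naor \cite{FKN}, in which Alice and Bob share a random string. Following Kawachi and Nishimura \cite{KN}, we let them share an entangled state. The referee holds no part of this state, and our messages are classical.

The basic problem is to determine how long the messages must be for the worst $f$. For $a=b=n$ the known lower bounds are linear in $n$. To our knowledge the best upper bound valid for all $f$, with or without entanglement, has been $O(2^{n/2})$; see \cite{BIKK}. In this paper we close the gap in the entangled model. For $z\in\FF$ put
\[
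\cQ^m_z:=\bigl\{\,((\xi,\alpha),(\eta,\beta))\in(\FF^m\times\FF)^2 \ :\ \lan\xi,\eta\ran+\alpha+\beta=z\,\bigr\}.
\]

\begin{Thm}\label{thm: main}
Let $m=a+b$. For every $f:\FF^a\times\FF^b\to\FF$ there is a protocol in which Alice and Bob share $2^m+3m+1$ EPR pairs, each of them sends $m+1$ bits, and on every input $(x,y)$ the pair of messages is uniformly distributed on $\cQ^m_{f(x,y)}$.
\end{Thm}

Thus the protocol is perfectly correct and perfectly private. Neither the shared state nor the referee's rule depends on $f$. The length is optimal up to a constant factor (see \S~\ref{sub: lower}), so the worst-case cost of two-party PSM with entanglement is $\Theta(n)$.

Inner products have a well-known short PSM protocol, which we recall in \S~\ref{sub: mask}. Hence it is enough to convert $f$, without communication, into an inner product of short vectors. The next theorem does this.

\begin{Thm}\label{thm: strategy}
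Let $c:\FF^m\to\FF$ be any function with $c(0)=0$. Suppose that Alice and Bob share $2^m+m$ EPR pairs and receive $x,y\in\FF^m$, respectively. Then, without communicating, they can produce $p,q\in\FF^m$, respectively, such that with probability one
\begin{equation}\label{eqn: main}
\lan x+y,\ p+q\ran=c(x+y).
\end{equation}
\end{Thm}

Someone who knows $x+y$ but not $c$ can read $c(x+y)$ off from $p$ and $q$. This is what is needed for private information retrieval (PIR) in the sense of Chor, Goldreich, Kushilevitz and Sudan \cite{CGKS}.

\begin{Thm}\label{thm: PIR}
Let $m=\lceil\log(N+1)\rceil$. Two entangled servers holding an $N$-bit database admit a one-round PIR scheme with a classical user, perfect correctness, perfect privacy, and $4m$ bits of communication in total. With $6m+2$ bits one can ensure in addition that any pair of queries reveals at most one bit of the database.
\end{Thm}

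Here the servers use $O(N)$ EPR pairs per query, and their operations have circuits of size polynomial in $N$. The order $\log N$ is optimal.

We now compare these results with earlier work. Without entanglement, PSM for a random function needs $(3-o(1))n$ bits \cite{AHMS}, and as many qubits if the messages are quantum \cite{KN}. In \cite{KN} entanglement is shown to save a factor of two for a total function and an exponential factor for a partial function. Theorem~\ref{thm: total} gives an exponential saving for a total function. For other separations in the simultaneous message model, which concern relations and partial functions, see \cite{GKRW, Gav}. For conditional disclosure of secrets \cite{GIKM}, the best general bound we know is $2^{O(\sqrt{n\log n})}$, due to Liu, Vaikuntanathan and Wee \cite{LVW} and carried over to the quantum setting in \cite{ABMSV}. Corollary~\ref{cor: CDS} lowers it to $O(n)$ in the presence of entanglement.

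For classical two-server PIR, Dvir and Gopi \cite{DG} achieve communication $N^{O(\sqrt{\log\log N/\log N})}$. Wehner and de Wolf \cite{WW} prove the lower bound $(5-o(1))\log N$, so for large $N$ no classical scheme matches Theorem~\ref{thm: PIR}. Entangled servers were used by Song and Hayashi \cite{SH} to improve the download rate for long records, with queries whose length is linear in the number of records. A single-server scheme with logarithmic communication appears in \cite{KLLR}. It needs quantum messages, entanglement between the user and the server, and a server who follows the protocol.

The strategy of Theorem~\ref{thm: strategy} has the shape of the distributed Deutsch--Jozsa strategy of Brassard, Cleve and Tapp \cite{BCT}, and its final measurement is the one in Simon's algorithm \cite{Sim}. The difference is that the signs applied in \cite{BCT} are replaced by noncommuting involutions, whose commutators record the function $c$. The use of anticommuting observables on a maximally entangled state goes back to Tsirelson \cite{Tsi}.

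Our results concern communication only. The entanglement in Theorem~\ref{thm: main} is exponential in $m$. We do not improve any bound in the classical models, and we do not know an analogue of Theorem~\ref{thm: main} for three or more senders.

\medskip

\noindent{\em Conventions}: The symbol $\lan\,,\ran$ denotes the dot product over $\FF$, and logarithms are to base $2$. Hilbert spaces are finite dimensional. For a finite set $S$ we write $\cH_S$ for the Hilbert space with orthonormal basis $\ket{s}$, $s\in S$. Transposes are taken in this basis. An EPR pair is the state $(\ket{0}\ket{0}+\ket{1}\ket{1})/\sqrt2$, with one qubit held by each party. Measuring it gives a shared random bit. Finally,
$X=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and
$Z=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$.

\section{Exchange relations and masking}

This section collects the standard ingredients, in the form in which we use them.

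\subsection{The maximally entangled state}
For a finite set $S$ let
\[
\Phi_S:=|S|^{-1/2}\sum_{s\in S}\ket{s}\ket{s}\in\cH_S\ot\cH_S .
\]
For $S=\FF^k$ this is a product of $k$ EPR pairs. If $M$ and $M'$ are operators on $\cH_S$, then
\begin{equation}\label{eqn: transpose}
(M\ot M')\,\Phi_S=(MM'^{\,T}\ot 1)\,\Phi_S .
\end{equation}
Indeed, on both sides the coefficient of $\ket{i}\ket{j}$ is $|S|^{-1/2}\sum_s M_{is}M'_{js}$.

\subsection{Involutions with prescribed commutators}\label{sub: inv}
Let $G$ be a finite set with a total order. Let $e:G\times G\to\FF$ be symmetric with $e(t,t)=0$ for all $t$. Consider the space $\cK:=(\CC^2)^{\ot G}$, which has one qubit for each element of $G$, and let $\Phi\in\cK\ot\cK$ be the product of $|G|$ EPR pairs. Write $X_t$, $Z_t$ for $X$, $Z$ acting on the qubit $t$. As in the Jordan--Wigner construction, define
\begin{equation}\label{eqn: g}
g_t:=X_t\prod_{s<t}Z_s^{\,e(s,t)},\qquad t\in G .
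\end{equation}

\begin{Lem}\label{lem: exchange}
Each $g_t$ is unitary, and for all $s,t\in G$ we have
\begin{equation}\label{eqn: exchange}
(g_s\ot g_t)\,\Phi=(-1)^{e(s,t)}\,(g_t\ot g_s)\,\Phi .
\end{equation}
\end{Lem}

\begin{proof}
The factors in \eqref{eqn: g} are real symmetric involutions acting on distinct qubits. So $g_t$ is a real symmetric involution, and in particular it is unitary. By \eqref{eqn: transpose} it remains to check that $g_sg_t=(-1)^{e(s,t)}g_tg_s$.

This is clear for $s=t$, so let $s<t$. On a qubit $j<s$ both operators act by powers of $Z$. On a qubit $j>s$ the operator $g_s$ acts trivially. On the qubit $s$ they act by $X$ and $Z^{e(s,t)}$, and $XZ=-ZX$.
\end{proof}

\subsection{The Fourier measurement}
Now let $G=\FF^m$. For $u\in G$ let $T_u$ be the translation $\ket{t}\mapsto\ket{t+u}$ of $\cH_G$. The vectors
\[
\chi_p:=|G|^{-1/2}\sum_{t\in G}(-1)^{\lan p,t\ran}\ket{t},\qquad p\in G,
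\]
form an orthonormal basis of $\cH_G$, called the Fourier basis. They satisfy $T_u\chi_p=(-1)^{\lan u,p\ran}\chi_p$.

\begin{Prop}\label{prop: Fourier}
Let $\mathcal L$ be a Hilbert space and let $\Psi\in\cH_G\ot\cH_G\ot\mathcal L$ be a unit vector. Suppose that
\[
(T_u\ot T_u\ot1)\,\Psi=(-1)^{z}\,\Psi
\]
for some $u\in G$ and $z\in\FF$. If the first two factors are measured in the Fourier basis, then the outcomes $p$, $q$ satisfy $\lan u,p+q\ran=z$ with probability one.
\end{Prop}

\begin{proof}
Write $\Psi=\sum_{p,q}\chi_p\ot\chi_q\ot v_{p,q}$. The outcome $(p,q)$ has probability $\|v_{p,q}\|^2$. The hypothesis says that $(-1)^{\lan u,p+q\ran}v_{p,q}=(-1)^z v_{p,q}$. Hence $v_{p,q}=0$ unless $\lan u,p+q\ran=z$.
\end{proof}

\subsection{Masking an inner product}\label{sub: mask}
Suppose that Alice holds $(\xi,\alpha)\in\FF^\ell\times\FF$, that Bob holds $(\eta,\beta)\in\FF^\ell\times\FF$, and that they share a uniformly random $(r,s,w)\in\FF^\ell\times\FF^\ell\times\FF$. They compute, respectively,
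\begin{align*}
(\xi',\alpha')&:=\bigl(\xi+r,\ \alpha+\lan\xi+r,s\ran+w\bigr),\\
(\eta',\beta')&:=\bigl(\eta+s,\ \beta+\lan r,\eta\ran+w\bigr).
\end{align*}
This is the usual classical PSM protocol for the inner product.

\begin{Lem}\label{lem: mask}
For fixed $\xi,\alpha,\eta,\beta$, the pair $((\xi',\alpha'),(\eta',\beta'))$ is uniformly distributed on $\cQ^\ell_z$, where $z=\lan\xi,\eta\ran+\alpha+\beta$.
\end{Lem}

\begin{proof}
We have $\lan\xi',\eta'\ran=\lan\xi,\eta\ran+\lan r,\eta\ran+\lan\xi+r,s\ran$, and therefore $\lan\xi',\eta'\ran+\alpha'+\beta'=z$. The map $(r,s,w)\mapsto(\xi',\eta',\alpha')$ is a bijection. Each triple $(\xi',\eta',\alpha')$ extends to exactly one point of $\cQ^\ell_z$.
\end{proof}

\section{Proofs of Theorems}

We first fix the models. Then we prove the three theorems of \S~\ref{sec: intro} and derive some consequences.

\subsection{The models}

\begin{Def}\label{def: protocol}
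A {\em strategy} consists of a bipartite state, fixed independently of the inputs, and for each party and each of that party's inputs a measurement on that party's side. An {\em entangled protocol} is a strategy whose outcomes are bit strings of fixed lengths, together with a referee who computes one bit from the two strings, possibly at random. The pair of strings is the {\em transcript}, and its total length is the {\em cost}.

Let $f$ be a Boolean function, possibly defined on only some of the pairs $(x,y)$. An entangled protocol is an {\em $\epsilon$-PSM protocol} for $f$ if there are distributions $D_0$, $D_1$ with the following property. On every input in the domain of $f$, the referee outputs $f(x,y)$ with probability at least $1-\epsilon$, and the transcript is within total variation distance $\epsilon$ of $D_{f(x,y)}$.
\end{Def}

Two strategies can be composed by letting each party use the outcome of the first as an input to the second. We always take the tensor product of the two shared states. Then, conditioned on the outcomes of the first strategy, the second behaves exactly as it does on fixed inputs.

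\begin{Def}\label{def: PIR}
In a one-round {\em PIR scheme with entangled servers}, two servers hold the same database $A\in\FF^N$. A user with an index $i$ draws a pair of classical queries at random and sends one to each server. The servers follow a strategy, which may depend on $A$, with the queries as inputs, and return the outcomes. All messages have fixed lengths. The scheme is {\em perfectly correct} if the user always recovers $A_i$. It is {\em perfectly private} if the distribution of each single query does not depend on $i$.
\end{Def}

A server receives nothing except its query, and the other server's measurement does not affect its reduced state. So privacy holds also against a server who deviates from the scheme, as long as the two servers do not communicate.

\subsection{Proof of Theorem \ref{thm: strategy}}\label{sub: pf strategy}
Let $G=\FF^m$, with any total order, and put $e(s,t):=c(s+t)$. This function is symmetric, and it vanishes on the diagonal because $c(0)=0$. Let $\cK$, $\Phi$ and $g_t$ be as in \S~\ref{sub: inv}.

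Each party holds a copy of $\cH_G\ot\cK$. The shared state is $\Phi_G\ot\Phi$, which consists of $m+2^m$ EPR pairs. For $x\in G$ define an operator on $\cH_G\ot\cK$ by
\[
W_x:\ \ket{t}\ot v\ \longmapsto\ \ket{t+x}\ot g_{t+x}v .
\]
It is unitary, being $T_x\ot1$ followed by a block diagonal unitary operator. Alice applies $W_x$ and Bob applies $W_y$. Then each of them measures the factor $\cH_G$ in the Fourier basis. Let $p$ and $q$ be the outcomes.

We list the two factors $\cH_G$ first. The state just before the measurement is
\[
\Psi=|G|^{-1/2}\sum_{t\in G}\ket{t+x}\,\ket{t+y}\ot(g_{t+x}\ot g_{t+y})\,\Phi .
\]
Put $u=x+y$. Translation by $u$ interchanges $t+x$ and $t+y$, and $e(t+x,t+y)=c(u)$ for every $t$. Therefore
\begin{align*}
(T_u\ot T_u\ot1)\,\Psi
&=|G|^{-1/2}\sum_{t}\ket{t+y}\,\ket{t+x}\ot(g_{t+x}\ot g_{t+y})\,\Phi\\
&=(-1)^{c(u)}\,|G|^{-1/2}\sum_{t}\ket{t+y}\,\ket{t+x}\ot(g_{t+y}\ot g_{t+x})\,\Phi\\
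&=(-1)^{c(u)}\,\Psi .
\end{align*}
The second equality is \eqref{eqn: exchange}, and the third is the substitution $t\mapsto t+u$. Proposition~\ref{prop: Fourier} now gives $\lan u,p+q\ran=c(u)$, which is \eqref{eqn: main}. \qed

\medskip

The operator $W_x$ is a translation followed by at most $4^m$ gates $X$ or $Z$, each controlled on one basis state of $\cH_G$. Hence the strategy has circuits of size polynomial in $2^m$.

\subsection{Proof of Theorem \ref{thm: main}}\label{sub: pf main}
Write $\FF^m=\FF^a\oplus\FF^b$ and define $c(x,y):=f(x,y)+f(0,0)$. Alice and Bob follow the strategy of Theorem~\ref{thm: strategy} on the inputs $(x,0)$ and $(0,y)$. Write the outcomes as $p=(p_1,p_2)$ and $q=(q_1,q_2)$. By \eqref{eqn: main},
\[
f(x,y)=f(0,0)+\lan x,p_1+q_1\ran+\lan y,p_2+q_2\ran .
\]
Alice knows
\[
\xi:=(x,p_2)\in\FF^m,\qquad \alpha:=f(0,0)+\lan x,p_1\ran,
\]
and Bob knows
\[
\eta:=(q_1,y)\in\FF^m,\qquad \beta:=\lan y,q_2\ran .
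\]
In these terms we have, with probability one,
\begin{equation}\label{eqn: inner}
f(x,y)=\lan\xi,\eta\ran+\alpha+\beta .
\end{equation}

The parties obtain $(r,s,w)$ by measuring $2m+1$ further EPR pairs, and they send the masked values of \S~\ref{sub: mask}. By Lemma~\ref{lem: mask} and \eqref{eqn: inner}, the transcript conditioned on any possible $(p,q)$ is uniform on $\cQ^m_{f(x,y)}$. Hence the same holds without conditioning. \qed

\subsection{Consequences}
Theorem~\ref{thm: main} can be applied to the referee of another protocol. It shows that, with entanglement and classical messages, privacy costs only a constant factor for every individual function.

\begin{Cor}\label{cor: free}
If an entangled protocol of cost $k$ computes $f$ with error probability at most $\epsilon$, then $f$ has an $\epsilon$-PSM protocol of cost $2k+2$.
\end{Cor}

\begin{proof}
The parties produce their original messages but do not send them. If the original referee uses randomness, they fix it by means of shared randomness. Her output is then a Boolean function of the two messages, known to both parties. They run the protocol of Theorem~\ref{thm: main} for this function.

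The new referee does not need to know the function. The new transcript is uniform on $\cQ^k_z$, where $z$ is distributed as the output of the original protocol. Take $D_z$ to be the uniform distribution on $\cQ^k_z$.
\end{proof}

In {\em conditional disclosure of secrets} the referee knows $x$ and $y$, and Alice holds a secret. The referee must recover the secret if $f(x,y)=1$ and must learn nothing about it if $f(x,y)=0$.

\begin{Cor}\label{cor: CDS}
For every $f:\FF^n\times\FF^n\to\FF$, entangled parties can conditionally disclose one bit with $4n+4$ bits of communication, and one qubit with $8n+8$ bits and one qubit of communication. Correctness and secrecy are perfect.
\end{Cor}

\begin{proof}
For a secret bit $\sigma$, apply Theorem~\ref{thm: main} to the function $((x,\sigma),y)\mapsto\sigma f(x,y)$.

For a secret qubit, Alice picks uniform bits $\sigma_1$, $\sigma_2$, applies $X^{\sigma_1}Z^{\sigma_2}$ to the qubit, and sends it. The two bits are disclosed by two independent runs of the first protocol. If $f(x,y)=1$, the referee undoes the operator. If $f(x,y)=0$, the classical messages are independent of $(\sigma_1,\sigma_2)$, and averaging over these bits replaces the qubit by the maximally mixed state.
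\end{proof}

A {\em nonlocal box} \cite{PR} takes one bit from each party and returns to each a uniformly random bit, such that the sum of the outputs is the product of the inputs. Suppose that all boxes are used in parallel, and that each party adds up its outputs and one more local bit. We ask that the two resulting bits always sum to $f(x,y)$. Classically the number of boxes needed is, up to an additive constant, the rank of the matrix $(f(x,y))$ over $\FF$; see \cite{KKLR}. For the equality function this rank is $2^n$.

\begin{Cor}\label{cor: boxes}
With shared entanglement, $2n$ parallel nonlocal boxes suffice for every $f:\FF^n\times\FF^n\to\FF$.
\end{Cor}

\begin{proof}
Put $(\xi_j,\eta_j)$ into the $j$-th box and use \eqref{eqn: inner}.
\end{proof}

\subsection{Proof of Theorem \ref{thm: PIR}}
Since $N\le2^m-1$, we may label the entries of the database $A$ by distinct nonzero vectors of $\FF^m$. Put $c(u)=A_u$ if $u$ is a label and $c(u)=0$ otherwise.

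To retrieve $A_u$ the user draws $x\in\FF^m$ uniformly. She sends $x$ to the first server and $y=x+u$ to the second. Each query is uniform, so the scheme is perfectly private. The servers follow the strategy of Theorem~\ref{thm: strategy} and return $p$ and $q$. By \eqref{eqn: main} we have $A_u=\lan u,p+q\ran$. Each of the four messages has $m$ bits.

For the second assertion, rewrite \eqref{eqn: main} as
\[
c(x+y)=\bigl\lan(x,p),(q,y)\bigr\ran+\lan x,p\ran+\lan y,q\ran .
\]
The servers apply the masking of \S~\ref{sub: mask} with $\ell=2m$ and return $2m+1$ bits each. For arbitrary queries $x$ and $y$, the pair of answers is uniform on $\cQ^{2m}_{c(x+y)}$. So its distribution depends on the database only through the bit $c(x+y)$. \qed

\subsection{A separation for a total function}\label{sub: total}
Let $H=\FF^h$. Alice receives a matrix $A\in\FF^{H\times H}$ and a row index $x\in H$. Bob receives a matrix $B\in\FF^{H\times H}$ and a column index $y\in H$. Define
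\[
F_h\bigl((A,x),(B,y)\bigr):=\begin{cases}A_{xy}&\text{if }A=B,\\ 0&\text{otherwise.}\end{cases}
\]
This is a total function with $4^h+h$ input bits on each side. It is a two-party form of the generalized addressing function of Babai, G\'al, Kimmel and Lokam \cite{BGKL}. The lower bound below combines their argument with Nayak's bound for random access codes \cite{Nay}. Let $\mathrm H$ denote the binary entropy function.

\begin{Thm}\label{thm: total}
For every $j\ge1$ the function $F_h$ has a $2^{-j}$-PSM protocol of cost $8h+4j+6$.

On the other hand, consider a simultaneous message protocol with quantum messages and public randomness, but without entanglement, which computes $F_h$ with error at most $1/3$. Whether or not it is private, it sends at least $(1-\mathrm H(1/3))\,2^h$ qubits.
\end{Thm}

\begin{proof}
Alice acts as in Theorem~\ref{thm: main} for the function $(x,y)\mapsto A_{xy}$, and Bob acts as in that theorem for $(x,y)\mapsto B_{xy}$. This makes sense because the shared state does not depend on the function. In addition they choose $j$ shared uniformly random linear forms on $\FF^{H\times H}$ and send the values of these forms at $A$ and at $B$. The referee outputs $0$ if the two lists of values differ, and otherwise decodes as in Theorem~\ref{thm: main}.

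If $A=B$, she is always right. If $A\ne B$, the lists agree with probability $2^{-j}$. The cost is $2(2h+1)+2j$, and Corollary~\ref{cor: free} gives the first assertion.

For the second assertion, let $k$ be the total number of qubits sent and let $R$ be the public randomness. Take $A=B$ uniformly at random. Without entanglement, the two messages are in a product state once the inputs and $R$ are fixed. Let $M$ be the tensor product of Alice's messages on the inputs $(A,x)$ for all $x\in H$ and of Bob's messages on the inputs $(A,y)$ for all $y\in H$, all prepared with the same $R$. Then $M$ consists of $2^hk$ qubits.

For any given $(x,y)$, applying the referee to two of these messages recovers $A_{xy}$ from $(M,R)$ with probability at least $2/3$. Writing $I$ for mutual information, we get
\[
2^hk\ \ge\ I(A:M\mid R)\ \ge\ \sum_{x,y\in H}I(A_{xy}:M\mid R)\ \ge\ 4^h\bigl(1-\mathrm H(1/3)\bigr).
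\]
The first inequality is Holevo's bound. The second follows from the chain rule and strong subadditivity, since the bits $A_{xy}$ are independent of each other and of $R$. The third follows from data processing and Fano's inequality.
\end{proof}

\subsection{Lower bounds}\label{sub: lower}
It remains to justify the two optimality claims of \S~\ref{sec: intro}. Neither of them uses privacy.

\subsubsection{Simultaneous messages}
Cleve, van Dam, Nielsen and Tapp \cite{CDNT} proved that two parties need $\Omega(n)$ bits of communication to compute the inner product on $\FF^n\times\FF^n$, even with arbitrary prior entanglement. An entangled protocol in the sense of Definition~\ref{def: protocol} gives such a two-party protocol if Bob plays the referee. So the cost $4n+2$ of Theorem~\ref{thm: main} for $a=b=n$ has the optimal order.

\subsubsection{Information retrieval}

\begin{Lem}
Suppose that a perfectly correct scheme as in Definition~\ref{def: PIR} has queries of total length $k_1$ and answers of total length $k_2$. Then $N\le2^{k_1}k_2$. In particular $k_1+k_2\ge\log N$.
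\end{Lem}

\begin{proof}
For each index $i$ fix one possible value of the user's randomness. It determines a pair of queries $\kappa(i)$ and a decoding map $\Delta_i$.

Fix a pair of queries $\kappa$ and let $J$ be the set of indices $i$ with $\kappa(i)=\kappa$. For each database $A$ choose a pair of answers $w(A)$ to $\kappa$ that has positive probability. Perfect correctness gives $\Delta_i(w(A))=A_i$ for all $i\in J$. Hence $w$ takes at least $2^{|J|}$ values, and so $|J|\le k_2$. Summing over the $2^{k_1}$ choices of $\kappa$ gives $N\le 2^{k_1}k_2$.
\end{proof}

\end{document}
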